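# Slices beyond MGL: coefficients, sharp connectivity, and convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spitzweck determined the slice tower of MGL assuming the Hopkins–Morel equivalence, which is now a theorem. We extend his result from MGL to spectra $A\wedge E$, where $A$ has free MGL-homology and $E$ is any compact motivic spectrum. No prime is inverted. We prove that $f_n(A/\eta)$ is $\lfloor 2n/3\rfloor$-connective, and that this bound is optimal. We deduce that over every finite-dimensional Noetherian base the slice filtration on a compact spectrum is the $\eta$-adic filtration, up to a bounded shift. This proves Levine's conjecture on the $I$-adically completed slice tower. It also proves Voevodsky's convergence conjecture, integrally, over all perfect fields of finite 2-cohomological dimension.

## 1. Introduction

Schemes are quasi-compact and quasi-separated. We write $f_n$ and $s_n$ for the effective covers and slices in $\mathrm{SH}(S)$, and put $H\mathbb Z=s_0\mathbf 1$. Let $\eta\colon S^{1,1}\to\mathbf 1$ be the Hopf map and $L=\mathbb Z[x_1,x_2,\dots]$ the Lazard ring, with $|x_i|=i$.

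A spectrum is *$m$-connective* if it is generated under colimits and extensions by spectra $\Sigma^{a,b}U_+$ with $U$ smooth and $a-b\ge m$. It is *bounded below* if this holds for some $m$. For an abelian group $G$, we write $X\otimes G$ for the smash product of $X$ with a Moore spectrum for $G$.

### 1.1 Previously known results

The main theorem of Spitzweck [Sp, §4] and its proof say that if $\mathrm{MGL}/(x_1,x_2,\dots)$ is the zero slice of MGL, then

$$f_n\mathrm{MGL}\simeq\operatorname*{hocolim}_{|\mu|\ge n}\Sigma^{2|\mu|,|\mu|}\mathrm{MGL},\qquad s_n\mathrm{MGL}\simeq\Sigma^{2n,n}H\mathbb Z\otimes L_n. \tag{1}$$

Here $\mu$ runs over monomials in the $x_i$. This computes the slices, shows that $f_n\mathrm{MGL}$ is $n$-connective, and so gives convergence of the tower.

Hoyois [Ho], following Hopkins and Morel, proved the hypothesis over fields after inverting the exponential characteristic. Bachmann and Hopkins [BH26, Thm. 7.2] have now proved it integrally over every base. Thus the case of MGL itself is settled. For other spectra, the best results I know are the following.

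*Slices.* These have been computed, away from the residue characteristics, for quotients of MGL [LT], for the sphere [Le14, RSØ], and for MSL [NRZ]. Emming [Em] treats a class of 2-complete spectra over $\mathbb C$.

*Completion.* Röndigs, Spitzweck and Østvær [RSØ] identified slice completion with $\eta$-completion for cellular spectra of finite type, away from the characteristic.

*Convergence.* Voevodsky [Vo, Conj. 13] conjectured that for a finite spectrum $E$ over a perfect field $k$, the slice filtration on the homotopy sheaves of each $f_mE$ is separated.

- Kriz observed that this fails over $\mathbb R$ (see [Le13]).
- Levine [Le13, Thm. 4] proved it when $k$ has finite cohomological dimension, after inverting the exponential characteristic $p$. He asked about the $p$-torsion.
- Levine conjectured that the $I(k)$-completed tower converges when $k$ has finite virtual cohomological dimension [Le13, Conj. 5]. Here $I(k)\subset GW(k)$ is the augmentation ideal. He had shown that the slice filtration on the zeroth homotopy of the sphere is $I$-adic [Le11].
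- Bachmann, Elmanto and Østvær [BEØ, Thm. 1.1] proved a derived version of that conjecture. It concerns spectra on which $\rho=[-1]$ and an integer prime to the characteristic both act nilpotently.

### 1.2 Results

Let $B$ be $\operatorname{Spec}\mathbb Z$ or the spectrum of a field.

**Definition.** A spectrum $A\in\mathrm{SH}(B)$ is *even* if it is effective and bounded below, and $\mathrm{MGL}\wedge A$ is a sum of MGL-modules $\Sigma^{2i,i}\mathrm{MGL}$ with $i\ge0$.

Examples are $\mathbf 1$, $\mathbf 1/\eta$, MGL, MSL, MSp, and their smash products. Cellularity is not required. For even $A$, the group $\mathrm{MGL}_*A=\pi_{2*,*}(\mathrm{MGL}\wedge A)$, computed over $B$, is an $MU_*MU$-comodule (see §3). Put

$$\mathrm{Ext}^{s,2q}(A)=\mathrm{Ext}^{s,2q}_{MU_*MU}(MU_*,\mathrm{MGL}_*A).$$

We also write $A$ for its pullback to a $B$-scheme $S$.

Say that $E\in\mathrm{SH}(S)$ has *width $\le d$* if $E$ is effective and $f_{d+1}(H\mathbb Z\wedge E)=0$. By Lemma 3.1, $V_+$ has width $\le d$ for every smooth $V/S$ of relative dimension $\le d$, proper or not.

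**Theorem A (slices).** *Let $A$ be even and let $S$ be any $B$-scheme.*

1. *The tower $f_\bullet A$ commutes with pullback to $S$, and*
$$s_qA\simeq\bigoplus_{s=0}^q\Sigma^{2q-s,q}H\mathbb Z\otimes\mathrm{Ext}^{s,2q}(A).$$
2. *If $E\in\mathrm{SH}(S)$ has width $\le d$, there are maps over $A\wedge E$*
$$f_{n+d}(A\wedge E)\longrightarrow (f_nA)\wedge E\longrightarrow f_n(A\wedge E).$$
*Moreover $s_n(A\wedge E)$ has a finite filtration with layers*
$$\bigoplus_s\Sigma^{2q-s,q}s_{n-q}(H\mathbb Z\wedge E)\otimes\mathrm{Ext}^{s,2q}(A),\qquad n-d\le q\le n.$$

**Theorem B (connectivity).** *Let $A$ be even, let $S$ be a nonempty $B$-scheme, and let $n\ge0$.*

1. *Suppose $\eta$ acts nilpotently on $A$ over $B$. Then $f_nA$ is $m$-connective over $S$ if and only if $\mathrm{Ext}^{s,2q}(A)=0$ whenever $q\ge n$ and $q-s<m$.*
2. *For every even $A$, the spectrum $f_n(A/\eta)$ is $\lfloor2n/3\rfloor$-connective. This is optimal for $A=\mathbf 1$ and every $n$ divisible by $6$.*

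For $A=\mathrm{MGL}$ the Ext groups are $L$, concentrated in $s=0$. So the case $A=\mathrm{MGL}$, $E=\mathbf 1$ of these theorems is the slice formula and connectivity statement of Spitzweck, in the unconditional form of [BH26].

For $Y=\Sigma^{a,b}U_+$ with $U$ smooth, the group $G=[Y,X]$ has a slice filtration and an $\eta$-adic filtration:

$$F^nG=\operatorname{im}\big([Y,f_nX]\to G\big),\qquad J^nG=\operatorname{im}\big(\eta^n\colon[Y,\Sigma^{n,n}X]\to G\big).$$

Call $X\in\mathrm{SH}(S)$ *admissible* if $X=f_m(A\wedge E)$ with $A$ even, $E$ compact and $m\in\mathbb Z$. All compact spectra and all their effective covers are admissible.

**Theorem C (the slice filtration is $\eta$-adic).** *Let $S$ be Noetherian of finite Krull dimension and let $X$ be admissible. There is a constant $c$, depending only on $X$, $a-b$ and $\dim U$, such that*
$$F^{n+c}G\subseteq J^nG\subseteq F^{n-c}G\qquad\text{for all }n\ge0.$$
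*Moreover $X\to\lim_nX/f_nX$ is the $\eta$-completion of $X$.*

There is no hypothesis on cohomological dimension in Theorem C.

Put $\mathrm{vcd}_2(k)=\mathrm{cd}_2(k(\sqrt{-1}))$. In characteristic 2, both $\mathrm{cd}_2$ and $\mathrm{vcd}_2$ are automatically finite.

**Theorem D (convergence).** *Let $X$ be admissible over a perfect field $k$. Let $G$ be $[\Sigma^{a,b}U_+,X]$ or a stalk of a homotopy sheaf of $X$.*

1. *If $\mathrm{vcd}_2(k)<\infty$, the filtrations $F^nG$ and $I(k)^nG$ define the same topology. In particular the induced filtration on the $I(k)$-adic completion of $G$ is separated.*
2. *If $\mathrm{cd}_2(k)<\infty$, then $F^nG=0$ for $n\gg0$.*
3. *If $k$ is nonreal, of any cohomological dimension, then $F^nG$ is killed by a fixed power of $2$ for $n\gg0$.*

Part 1 proves Levine's conjecture, with no assumption at odd primes. Part 2 proves Voevodsky's conjecture integrally for these fields, including all finite fields and all algebraically closed fields. It answers Levine's question about $p$-torsion.

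**What is new.** Theorem A(1) is the descent argument of [Vo, Le14, RSØ], run in greater generality. The main new results are A(2), B, C and D. The use of $\mathbf 1/\eta\to\mathrm{MGL}$ to study slice completeness comes from [RSØ]. The proof of Theorem D uses Levine's idea of combining the homotopy coniveau tower with the action of Milnor–Witt $K$-theory [Le13].

I do not settle the 2-primary part of Voevodsky's conjecture for nonreal fields of infinite $\mathrm{cd}_2$. Theorem C reduces it to the absence of nonzero infinitely $\eta$-divisible classes.

## 2. Results used

We use the six operations on SH and the following results. Of the references, [BEM] and [BH26] are recent preprints.

**(K1)** The spectrum $H\mathbb Z=s_0\mathbf 1$ commutes with arbitrary base change [BEM]. Over $B$ it represents motivic cohomology ([Le08], [BHo, Thm. B.4]). In particular the mapping spectrum $\operatorname{map}(\mathbf 1_B,H\mathbb Z)$ is $\mathbb Z$ in degree $0$, and $[\mathbf 1_B,\Sigma^{2i,i}H\mathbb Z]=CH^i(B)=0$ for $i>0$.

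**(K2)** The fiber of $\mathbf 1\to\mathrm{MGL}$ is 1-effective [Sp, Thm. 3.1]. The spectrum MGL is connective, and $\mathbf 1/\eta\to\mathrm{MGL}$ is an equivalence on $\tau_{\le0}$ for the homotopy $t$-structure [Ho, Thm. 3.8, Cor. 3.9].

**(K3)** We have $\mathrm{MGL}/(x_1,x_2,\dots)\simeq H\mathbb Z$ [Ho, BH26]. Hence (1) holds over $B$, compatibly with $L\to\pi_{2*,*}\mathrm{MGL}$ [Sp]. In particular $H\mathbb Z$ is connective and $f_n\mathrm{MGL}$ is $n$-connective.

**(K4)** For $R=H\mathbb Z$ or MGL we have $R\wedge\mathrm{MGL}\simeq R[b_1,b_2,\dots]$, with $b_i$ in bidegree $(2i,i)$. The Hopf algebroid of MGL is induced from $(MU_*,MU_*MU)$ [NSØ, §6].

**(K5)** Let $S$ be Noetherian of finite dimension and let $Z$ be $m$-connective. Then
$$[\Sigma^{a,b}U_+,Z]=0\quad\text{if}\quad m>a-b+\dim S+\dim U.$$
This follows from the shifted stable connectivity theorem ([Dr], [BK, Cor. 3.12]) and the bound $\dim U$ on Nisnevich cohomological dimension.

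**(K6)** Over a perfect field, each $f_n$ preserves $m$-connective spectra [Ba, Prop. 4].

The functors $f_n$ and $s_n$ preserve colimits, and $f_n\Sigma^{a,b}=\Sigma^{a,b}f_{n-b}$. Connectivity and effectivity add under smash products and are preserved by pullback. If $x\in\pi_{**}\mathbf 1$, then $x^2$ acts as zero on $X/x$. We suppress the units that arise from permuting spheres.

**Lemma 2.1.** *Let $T\to X$ have cofiber $C$ with $f_rC=0$. Then $[W,T]\to[W,X]$ is bijective for every $r$-effective $W$. If $T$ is $n$-effective, there are unique homotopy classes $f_rX\to T\to f_nX$ over $X$. If also $n=r$, they are equivalences.*

*Proof.* We have $[W,C]=[W,\Sigma^{-1}C]=0$. The rest is the universal property of effective covers. ∎

## 3. Proof of Theorem A

### Part 1

We first work over $B$.

**Step 1.** Let $\mathcal T_q$ be the localizing subcategory generated by $\Sigma^{2q,q}H\mathbb Z$, and put $w(T)=\operatorname{map}(S^{2q,q},T)$. Every $T\in\mathcal T_q$ satisfies $f_{q+1}T=0$. Hence
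$$\operatorname{map}(\Sigma^{2q,q}H\mathbb Z,T)\simeq w(T).$$
So $\Sigma^{2q,q}H\mathbb Z$ is a compact generator of $\mathcal T_q$, and its endomorphism ring spectrum is $\mathbb Z$ by (K1). By Morita theory, $w$ induces an equivalence $\mathcal T_q\simeq D(\mathbb Z)$. Every object of $D(\mathbb Z)$ is the sum of its shifted homology groups, so
$$T\simeq\bigoplus_s\Sigma^{2q-s,q}H\mathbb Z\otimes\pi_{-s}w(T)\qquad(T\in\mathcal T_q). \tag{2}$$

**Step 2.** By (K1) and (K3), $\pi_{2q,q}s_j\mathrm{MGL}=0$ for $j>q$. By (K3) and (K5), $\pi_{2q,q}f_j\mathrm{MGL}=0$ for $j\gg0$. Hence $\pi_{2q,q}f_{q+1}\mathrm{MGL}=0$, and the map
$$\pi_{2q,q}\mathrm{MGL}=\pi_{2q,q}f_q\mathrm{MGL}\to\pi_{2q,q}s_q\mathrm{MGL}=L_q$$
is injective. It is surjective by the compatibility in (K3). Thus $\pi_{2*,*}\mathrm{MGL}=L$, and by (K4) the group $\mathrm{MGL}_*A$ is an $L$-free $MU_*MU$-comodule.

It also follows that if $M$ is a sum of spectra $\Sigma^{2i,i}\mathrm{MGL}$, then $s_qM\in\mathcal T_q$ and $w(s_qM)$ is the discrete group $\pi_{2q,q}M$. This identification is natural for all maps of spectra between such $M$.

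**Step 3.** Let $A^\bullet=\mathrm{MGL}^{\wedge(\bullet+1)}\wedge A$ be the cosimplicial Adams resolution. The fiber of $A\to\operatorname{Tot}_rA^\bullet$ is $\overline M^{\wedge(r+1)}\wedge A$, where $\overline M$ is the fiber of $\mathbf 1\to\mathrm{MGL}$. It is $(r+1)$-effective by (K2). Since $\operatorname{Tot}_r$ is a finite limit,
$$s_qA\simeq\operatorname{Tot}_rs_qA^\bullet\qquad\text{for all }r\ge q.$$

By Step 2, $s_qA\in\mathcal T_q$, and $w(s_qA)$ is the totalization of the cosimplicial group $\pi_{2q,q}A^\bullet$. By (K4) this is the cobar complex of $\mathrm{MGL}_*A$ in internal degree $2q$. Therefore
$$\pi_{-s}w(s_qA)=\mathrm{Ext}^{s,2q}(A).$$
The normalized cobar complex vanishes for $s>q$. Now (2) gives the formula over $B$. In particular each $s_qA$ is connective.

**Step 4.** Let $g\colon S\to B$. The spectrum $g^*f_nA$ is $n$-effective. The spectrum $g^*(A/f_nA)$ is a finite extension of the $g^*s_qA$ with $0\le q<n$. These are killed by $f_n$, by the formula just proved and (K1). Lemma 2.1 gives $g^*f_nA\simeq f_ng^*A$, and the formula over $S$ follows. ∎

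### Part 2

By Part 1,
$$s_qA\wedge E\simeq\bigoplus_s\Sigma^{2q-s,q}(H\mathbb Z\wedge E)\otimes\mathrm{Ext}^{s,2q}(A). \tag{3}$$
This is killed by $f_{q+d+1}$. Hence $f_{n+d}$ kills $(A/f_nA)\wedge E$. Since $(f_nA)\wedge E$ is $n$-effective, Lemma 2.1 gives the two maps.

Next apply $s_n(-\wedge E)$ to the tower $f_{n+1}A\to\dots\to f_0A=A$. The first term becomes zero. The layers are $s_n(s_qA\wedge E)$. By (3) they have the stated form and vanish for $q<n-d$. ∎

**Lemma 3.1.** *If $V/S$ is smooth of relative dimension $\le d$, then $V_+$ has width $\le d$. Every compact spectrum has a bigraded suspension that is connective and of finite width.*

*Proof.* By Mayer–Vietoris we may assume that $p\colon V\to S$ is separated, with trivial tangent bundle of rank $r\le d$. Smooth purity gives
$$H\mathbb Z\wedge V_+\simeq\Sigma^{2r,r}p_!p^*H\mathbb Z.$$
Choose a compactification $\bar p\colon\bar V\to S$ with boundary $h\colon D\to S$. By localization and (K1),
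$$p_!p^*H\mathbb Z\simeq\operatorname{fib}\big(\bar p_*\,s_0\mathbf 1_{\bar V}\to h_*\,s_0\mathbf 1_D\big).$$
Pullback preserves 1-effective spectra, so pushforward preserves the condition $f_1=0$. Thus $f_1$ kills this fiber, and $f_{r+1}(H\mathbb Z\wedge V_+)=0$.

The second claim follows because the compact spectra form the thick subcategory generated by the $\Sigma^{a,b}V_+$. ∎

The compactification may be singular, so no resolution or alteration is needed. This is why we need not invert the characteristic.

## 4. Proof of Theorem B

### Part 1

Assume the Ext vanishing. By Theorem A(1) it suffices to work over $B$, and $s_qA$ is $m$-connective for all $q\ge n$. Put $P=f_nA$. We must pass from the slices to $P$ without knowing that the tower converges.

**Step 1: $P$ is bounded below, and $\eta$ is nilpotent on $P$.**

The spectrum $A$ is bounded below and $A/f_nA$ is connective, so $P$ is bounded below.

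Suppose $\eta^t=0$ on $A$. Then $\eta^t\colon\Sigma^{t,t}P\to P$ becomes zero after composing with $P\to A$. Its source is $n$-effective, so it is zero.

**Step 2: $f_N(\mathrm{MGL}\wedge P)$ is $(N-n)$-connective for $N\ge n$.**

This spectrum is the fiber of
$$f_N(\mathrm{MGL}\wedge A)\to f_N\big(\mathrm{MGL}\wedge(A/f_nA)\big).$$
The source is a sum of spectra $\Sigma^{2i,i}f_{N-i}\mathrm{MGL}$, so it is $N$-connective by (K3).

The target is a finite extension of the spectra $f_N(\mathrm{MGL}\wedge s_qA)$ with $0\le q<n$. By (K4) and Theorem A(1), $\mathrm{MGL}\wedge s_qA$ is a sum of spectra $\Sigma^{2i,i}s_qA$. Such a summand is $i$-connective and is its own $(q+i)$-th slice. So $f_N$ keeps the summands with $i\ge N-q$ and kills the others. The target is therefore $(N-n+1)$-connective, and the claim follows.

**Step 3: $\mathrm{MGL}\wedge P$ is $m$-connective.**

Choose $N\ge\max(n,n+m)$ and consider the cofiber sequence
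$$\mathrm{MGL}\wedge f_NA\xrightarrow{\ u\ }\mathrm{MGL}\wedge P\to\mathrm{MGL}\wedge(f_nA/f_NA).$$
The third term is $m$-connective by hypothesis. The source of $u$ is $N$-effective, so $u$ factors through $f_N(\mathrm{MGL}\wedge P)$. That spectrum is $m$-connective by Step 2.

Let $v\colon\mathrm{MGL}\wedge P\to\tau_{<m}(\mathrm{MGL}\wedge P)$ be the truncation map. Then $vu=0$, so $v$ factors through the third term, and hence $v=0$. A truncation map is zero only if its target is zero.

**Step 4: $P$ is $m$-connective.**

Suppose $P$ is $r$-connective with $r<m$. The functor $\underline{\mathrm{Hom}}(P,-)$ sends $\mathrm{SH}_{\le r}$ to $\mathrm{SH}_{\le0}$. So (K2) and Step 3 give
$$\tau_{\le r}(P/\eta)\simeq\tau_{\le r}(\mathrm{MGL}\wedge P)=0.$$
Thus $P/\eta$ is $(r+1)$-connective. So is $P/\eta^t$, which is a finite extension of the spectra $\Sigma^{i,i}P/\eta$. By Step 1, $P$ is a retract of $P/\eta^t$, so $P$ is $(r+1)$-connective. Since $P$ is bounded below, induction on $r$ proves the claim.

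**The converse.** Suppose $f_nA$ is $m$-connective over $S$, and pull back to a geometric point. By (K6), $f_qA$ and hence $s_qA$ are $m$-connective for $q\ge n$. By Theorem A(1), $\pi_{2q-s,q}s_qA=\mathrm{Ext}^{s,2q}(A)$. By (K5) this group vanishes if $q-s<m$. ∎

### Part 2

We need a vanishing line of classical type (compare [AM]).

**Lemma 4.1.** *If $A$ is even, then $\mathrm{Ext}^{s,2q}(A/\eta)=0$ for $q<3s-2$.*

*Proof.* Since $\mathbf 1/\eta\simeq\Sigma^{-2,-1}\mathbb P^2$, its comodule is $MU_*(C\eta)$, where $C\eta=\Sigma^{-2}\mathbb{CP}^2$. The comodule of $A/\eta$ is $\mathrm{MGL}_*A\otimes_LMU_*(C\eta)$.

Filter $\mathrm{MGL}_*A$ by the degrees of its $L$-generators. This is a filtration by subcomodules, finite in each degree. Its quotients are sums of nonnegative shifts of $L$. So we may assume $A=\mathbf 1$.

Localize at a prime $p$ and pass to $BP$. In each internal degree the cobar complex consists of finitely generated free $\mathbb Z_{(p)}$-modules. By Nakayama's lemma it suffices to prove the vanishing for the comodule $BP_*(C\eta)/p$.

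Filter this comodule by powers of the invariant ideal $\mathfrak m=(p,v_1,v_2,\dots)$. Then filter $\operatorname{gr}_{\mathfrak m}(BP_*/p)$ by degree. Both filtrations are finite in each degree. We are reduced to showing
$$\mathrm{Ext}^{s,2q}_{\mathcal P}\big(\mathbb F_p,BP_*(C\eta)/\mathfrak m\big)=0\quad\text{for }q<3s-2,$$
where $\mathcal P=BP_*BP/\mathfrak m=\mathbb F_p[t_1,t_2,\dots]$.

Let $p=2$. After halving degrees, $\mathcal P$ is the dual Steenrod algebra and the comodule is the homology of the mod 2 Moore spectrum. Its dual is free over the exterior algebra on $Sq^1$. Adams's vanishing theorem [Ad, Thm. 2.1] gives vanishing for $q<T(s)$, where
$$T(4j)=12j,\quad T(4j+1)=12j+2,\quad T(4j+2)=12j+4,\quad T(4j+3)=12j+7.$$
In every case $T(s)\ge3s-2$.

Let $p$ be odd. Filtering by degree once more, we may replace the comodule by $\mathbb F_p$. The May spectral sequence [Ra, §3.2] starts from an algebra with the following generators, for $i\ge1$ and $j\ge0$:

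- exterior generators $h_{i,j}$ with $(s,q)=(1,\,p^j(p^i-1))$;
- polynomial generators $b_{i,j}$ with $(s,q)=(2,\,p^{j+1}(p^i-1))$.

All of them satisfy $q\ge3s$, except the exterior generator $h_{1,0}$ at $p=3$, which has $(s,q)=(1,2)$. So every nonzero monomial has $q\ge3s-1$. ∎

The spectrum $A/\eta$ is even, and $\eta^2$ acts on it as zero. If $\mathrm{Ext}^{s,2q}(A/\eta)\ne0$, then Lemma 4.1 gives
$$q-s\ge\lceil(2q-2)/3\rceil=\lfloor2q/3\rfloor.$$
Part 1 now shows that $f_n(A/\eta)$ is $\lfloor 2n/3\rfloor$-connective.

For optimality, work at the prime 3. There the Ext groups of the sphere are a summand of those of $C\eta$. All powers $\beta_1^j\in\mathrm{Ext}^{2j,12j}$ are nonzero [Ra, §6.4]. By Part 1, $f_{6j}(\mathbf 1/\eta)$ is not $(4j+1)$-connective. ∎

## 5. Proof of Theorem C

Write $X=f_m(A\wedge E)$. Suspending $X$ and $Y$ simultaneously leaves $J^\bullet$ unchanged and only reindexes $F^\bullet$. By Lemma 3.1 we may therefore assume that $E$ is connective of width $\le d$, with $d\ge0$, and that $m\ge0$.

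**The filtrations.** The spectrum $\Sigma^{n,n}X$ is $n$-effective, so $J^nG\subseteq F^nG$.

For the other inclusion, choose $N\ge m$ with
$$\lfloor2N/3\rfloor>a-b+\dim S+\dim U.$$
Applying $f_{i+1}$ to $\Sigma^{1,1}A\to A\to A/\eta$ gives a cofiber sequence
$$\Sigma^{1,1}f_iA\to f_{i+1}A\to f_{i+1}(A/\eta).$$
By Theorem B(2) and (K5),
$$[Y,\Sigma^{j,j}f_{i+1}(A/\eta)\wedge E]=0\qquad\text{for all }i\ge N\text{ and all }j.$$
Using this $n$ times shows that
$$[Y,\Sigma^{n,n}(f_NA)\wedge E]\to[Y,(f_{N+n}A)\wedge E] \tag{4}$$
is surjective.

For $i\ge m$, the map $(f_iA)\wedge E\to A\wedge E$ lifts uniquely to $X$. Consider the square

$$\begin{array}{ccc}\Sigma^{n,n}(f_NA)\wedge E&\longrightarrow&(f_{N+n}A)\wedge E\\ \downarrow&&\downarrow\\ \Sigma^{n,n}X&\xrightarrow{\ \eta^n\ }&X.\end{array}$$

It commutes after composing with $X\to A\wedge E$. Its upper left corner is $m$-effective, so it commutes.

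By Theorem A(2), the map $f_{N+n+d}X\to X$ factors through $(f_{N+n}A)\wedge E$. Together with (4) and the square, this gives
$$F^{n+N+d}G\subseteq J^nG.$$

**The completion.** The map $\eta^n$ is zero on $X/f_nX$, because its source is $n$-effective and its target is killed by $f_n$. Hence $\lim_nX/f_nX$ is $\eta$-complete. It remains to show that $\lim_nT_n=0$, where $T_n=(f_nX)/\eta$.

Put $W=(A/\eta)\wedge E$ and let $n\ge m$. The spectrum $T_n$ is $n$-effective, and the cofiber of $T_n\to W$ is killed by $f_{n+1}$. By Lemma 2.1 and Theorem A(2), the transition map $T_{n+d+1}\to T_n$ factors as
$$T_{n+d+1}\to f_{n+d+1}W\to f_{n+1}(A/\eta)\wedge E\to f_{n+1}W\to T_n.$$
By Theorem B(2), the connectivity of the middle term tends to infinity with $n$. By (K5), the tower $[Y,T_n]$ is therefore pro-zero for every $Y=\Sigma^{a,b}U_+$. The Milnor sequence gives $\lim_nT_n=0$. ∎

## 6. Proof of Theorem D

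Let $k$ be perfect, and put $\delta=\langle-1\rangle-1\in I(k)$. We use Morel's identification $[\mathbf 1,S^{n,n}]=K^{MW}_n(k)$ and the relation $\eta[u]=\langle u\rangle-1$ [Mo]. Let $\mathcal K_d$ be the class of finitely generated field extensions of $k$ of transcendence degree $\le d$.

**Lemma 6.1.** *Suppose $\mathrm{vcd}_2(k)<\infty$. For each $d$ there is $N$ such that $I(K)^N\subseteq\delta\,GW(K)$ for all $K\in\mathcal K_d$.*

*Proof.* In characteristic 2 we have $[K:K^2]\le2^d$, so $I(K)^{d+1}=0$ [Mi].

Otherwise take $N=\mathrm{vcd}_2(k)+d+1$. The Milnor conjecture [OVV] and the Arason–Pfister theorem give $I(K(\sqrt{-1}))^N=0$. So the image of $I(K)^N$ in $W(K)$ lies in the kernel of $W(K)\to W(K(\sqrt{-1}))$, which is $2W(K)$. Finally, $I(K)$ injects into $W(K)$, and $\delta\,GW(K)\subseteq I(K)$ maps onto $2W(K)$. ∎

The next proposition is a uniform vanishing statement, valid in every characteristic. Related completeness results in characteristic $\ne2$ are [BEØ, Thm. 1.1] and [BH20, Thm. 5.1].

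**Proposition 6.2.** *Suppose $\mathrm{vcd}_2(k)<\infty$. Let $Z\in\mathrm{SH}(k)$ be effective and connective, and suppose $\delta$ acts nilpotently on $Z$. Given $a,b,d$, there is $n$ such that $J^n[\Sigma^{a,b}U_+,Z]=0$ for all smooth $U$ of dimension $\le d$.*

*Proof.* Assume first that $k$ is infinite. Let $M^i_j$ be the Nisnevich sheaf associated with $U\mapsto[\Sigma^{i,0}U_+,\Sigma^{j,j}Z]$. It vanishes for $i<0$ by Morel's connectivity theorem. We evaluate on essentially smooth schemes by taking colimits. Let $\hat\Delta^p_K$ be the semilocalization of the algebraic $p$-simplex over $K$ at its vertices.

We use three standard facts, valid over infinite perfect fields of any characteristic.

**(a)** For a spectrum $Z'$ and a finitely generated field $K/k$, the spectrum $(s_0Z')(K)$ is the realization of the simplicial spectrum $Z'(\hat\Delta_K^\bullet)$ [Le08, §5.1, Thms. 7.1.1 and 9.0.3]; see also [BF, §4]. So this realization vanishes for $Z'=\Sigma^{j,j}Z$ with $j\ge1$.

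**(b)** The group $\pi_i\big((\Sigma^{j,j}Z)(\hat\Delta^p_K)\big)$ injects into $M^i_j(K(t_1,\dots,t_p))$. This is the Bloch–Ogus–Gabber theorem for semilocal schemes [CHK, §5].

**(c)** Each $M_*=M^i_*$ is an unramified graded module over Milnor–Witt $K$-theory [Mo, Fe]. A closed point $x\in\mathbb P^1_K$ with uniformizer $\pi$ has a residue map
$$\partial_x\colon M_{j+1}(K(t))\to M_j(K(x))$$
with kernel $M_{j+1}(\mathcal O_x)$. It commutes with $\eta$ and with $\langle u\rangle$ for $u\in\mathcal O_x^\times$. It sends $[\pi]\gamma$ to $\gamma(x)$ when $\gamma$ is unramified at $x$. Moreover
$$M_{j+1}(\mathbb G_{m,K})=M_{j+1}(K)\oplus[t]M_j(K).$$

We prove the following by induction on $i$.

> $(P_i)$ For every $d$ there is $r$ such that $\eta^r\colon M^i_{j+r}(K)\to M^i_j(K)$ is zero for all $j\ge1$ and all $K\in\mathcal K_d$.

This is trivial for $i<0$. Assume it in degrees below $i$, fix $d$, and write $M=M^i$. Let $R_j(K)\subseteq M_j(K)$ be the group of differences $\alpha(0)-\alpha(\infty)$, where $\alpha\in M_j(K(t))$ is unramified at $0$ and $\infty$.

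**Step 1.** *There is $u$ such that $\eta^uM_{j+u}(K)\subseteq R_j(K)$ for all $j\ge1$ and $K\in\mathcal K_d$.*

By (a) and (b), for $j\ge1$ there is a first-quadrant spectral sequence
$$E^1_{p,q}(j)=\pi_q\big((\Sigma^{j,j}Z)(\hat\Delta^p_K)\big)\Longrightarrow0.$$
Multiplication by $\eta$ gives maps of spectral sequences $E(j+1)\to E(j)$.

Since the abutment is zero, $E^2_{0,i}(j)$ has a natural filtration with $i$ layers, namely the images of the incoming differentials. These layers are subquotients of $E^1_{p,i-p+1}(j)$ for $2\le p\le i+1$.

Apply $(P_q)$ for $0\le q<i$ to the class $\mathcal K_{d+i+1}$. By (b), a single power $\eta^r$ induces zero on all these layers, for all target indices $j\ge1$. Hence $\eta^{ir}\colon E^2_{0,i}(j+ir)\to E^2_{0,i}(j)$ is zero.

The coordinate $t=t_1/t_0$ identifies $\hat\Delta^1_K$ with the semilocalization of $\mathbb P^1_K$ at $0$ and $\infty$. So $M_j(K)/R_j(K)$ is a quotient of $E^2_{0,i}(j)$. Take $u=ir$.

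**Step 2.** We prove the following by descending induction on $\ell$.

> $(Q_\ell)$ There is $v$ such that $I(K)^\ell\,\eta^vM_{j+v}(K)=0$ for all $j\ge1$ and all $K\in\mathcal K_d$.

For large $\ell$ this holds with $v=0$, by Lemma 6.1 and the nilpotence of $\delta$.

Suppose $(Q_{\ell+1})$ holds with exponent $v$. Let $j\ge1$ and $\phi\in I(K)^\ell$. Let $\alpha\in M_{j+v+1}(K(t))$ be unramified at $0$ and $\infty$. Put $\gamma=\phi\,\eta^{v+1}\alpha\in M_j(K(t))$, so that
$$[t]\gamma=(\langle t\rangle-1)\,\phi\,\eta^v\alpha.$$
At a closed point $x\in\mathbb G_{m,K}$ we have $K(x)\in\mathcal K_d$, and therefore
$$\partial_x([t]\gamma)=(\langle t(x)\rangle-1)\,\phi\,\eta^v\partial_x\alpha\in I(K(x))^{\ell+1}\eta^vM_{j+v}(K(x))=0.$$

By (c), $[t]\gamma=c_0+[t]c_1$ with $c_0$ and $c_1$ defined over $K$. Thus $[t](\gamma-c_1)$ is unramified at $0$ and $\infty$. Taking the residue at $0$ gives $\gamma(0)=c_1$. Since $[t]=-\langle-1\rangle[t^{-1}]$, taking the residue at $\infty$ gives $\gamma(\infty)=c_1$.

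Hence $\gamma(0)=\gamma(\infty)$, which says that $\phi\,\eta^{v+1}$ kills $R_{j+v+1}(K)$. By Step 1, $(Q_\ell)$ holds with exponent $v+1+u$.

The statement $(Q_0)$ is $(P_i)$ for the given $d$. This completes the induction on $i$.

**Step 3: from fields to smooth schemes.** Let $\dim U\le d$. The coniveau filtration on $[\Sigma^{i,0}U_+,\Sigma^{j,j}Z]$ has $d+1$ layers, compatibly with $\eta$. They are subquotients of
$$\bigoplus_{x\in U^{(e)}}M^{i+e}_{j-e}(k(x)),\qquad0\le e\le d.$$
Choose $r$ that works in $(P_i),\dots,(P_{i+d})$. Then $\eta^{(d+1)r}$ has zero image in $[\Sigma^{i,0}U_+,\Sigma^{j,j}Z]$ for every $j>d$. Since
$$[\Sigma^{a,b}U_+,\Sigma^{n,n}Z]=[\Sigma^{a-b,0}U_+,\Sigma^{n-b,n-b}Z],$$
the proposition follows for infinite $k$.

**Step 4: finite fields.** Let $k$ be finite. Choose $n$ that works over both its $\mathbb Z_2$-extension and its $\mathbb Z_3$-extension. By continuity, any $g\in J^n[\Sigma^{a,b}U_+,Z]$ vanishes over two finite extensions of $k$ of coprime degrees.

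If $g$ vanishes over $k'$, it is killed by the transfer composite $\mathbf 1\to(\operatorname{Spec}k')_+\to\mathbf 1$. This is an element of $GW(k)$ of rank $[k':k]$. So $g$ is killed by an element of rank one. Such an element is a unit because $I(k)$ is nilpotent. Hence $g=0$. ∎

**Proof of Theorem D.** Let $Y=\Sigma^{a,b}U_+$ and $G=[Y,X]$. All bounds below depend on $U$ only through $\dim U$, so they pass to stalks.

(1) Since $I(k)^n\subseteq\eta^nK_n^{MW}(k)$, Theorem C gives
$$I(k)^nG\subseteq J^nG\subseteq F^{n-c}G.$$

Conversely, fix $\nu\ge1$. The spectrum $X=f_m(A\wedge E)$ is $m$-effective, and it is bounded below by (K6). So a bigraded suspension of $X/\delta^\nu$ satisfies the hypotheses of Proposition 6.2. Choose $n$ with $J^n[Y,X/\delta^\nu]=0$. Then $J^nG$ lies in the kernel of $G\to[Y,X/\delta^\nu]$, which is $\delta^\nu G$. Thus
$$F^{n+c}G\subseteq J^nG\subseteq\delta^\nu G\subseteq I(k)^\nu G. \tag{5}$$

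(2) Here $k$ is nonreal and $\mathrm{vcd}_2(k)<\infty$. Since $k$ is nonreal, some power of $2$ kills $W(k)$, so $\delta$ is nilpotent. Apply (5) with $\delta^\nu=0$.

(3) Some $2^r$ kills $W(k)=K_{-1}^{MW}(k)$, so $2^r\eta=0$. By Theorem C, $2^rF^{c+1}G\subseteq2^rJ^1G=0$. ∎
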